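\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BS}{\mathbb S}\newcommand{\BV}{\mathbb V}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}\newcommand{\CD}{\mathcal D}
\newcommand{\CL}{\mathcal L}\newcommand{\CM}{\mathcal M}\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\Ext}{\mathcal{E}xt}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
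\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title[Siegel modular forms and smooth schemes over $\BZ$]
{On Siegel modular forms and smooth projective schemes over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the four-dimensional Galois representation of every level one Siegel
eigenform of degree two and cohomological weight, other than a Saito--Kurokawa lift,
occurs in the cohomology of a scheme which is smooth and projective over $\BZ$.
As a consequence, every level one algebraic cusp form on $\mathrm{PGL}_n$ of motivic
weight at most $22$ is realized by such a scheme.

More precisely, these representations are known to occur in the cohomology of smooth
proper Deligne--Mumford stacks over $\BZ$, whose stabilizers are wild at small primes.
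We remove the wild stabilizers by a geometric invariant theory construction, and obtain
smooth projective compactifications of $\CM_{2,n}$ over $\BZ$ for all $n\geq 7$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a scheme which is smooth and projective over $\BZ$. The Galois
representations $H^i(X_{\bar\BQ},\bar\BQ_\ell)$ are then unramified outside $\ell$ and
crystalline at $\ell$; one says that they have conductor one. The question of which
such $X$ exist is attributed to Grothendieck, cf.\ \cite[p.~242]{Ma} and the
introduction of \cite{Sc}. Its cohomological form asks which Galois representations of
conductor one arise in this way.

Most of the literature on this question consists of non-existence theorems. Abrashkin
\cite{Ab} and Fontaine \cite{Fo} prove that $h^{p,q}(X_\BC)=0$ for $p\neq q$ and
$p+q\leq 3$. Schr\"oer \cite{Sc} excludes Enriques surfaces; see \cite{BMP} for other
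surfaces and \cite{Ch} for hypersurfaces. The examples recorded in \cite{Sc}, such as
flag varieties, toric varieties and Hilbert schemes of points in the plane, all have
cohomology of Tate type.

On the automorphic side the picture is much more precise. By the conjectures of
Langlands, an irreducible constituent of $H^i(X_{\bar\BQ},\bar\BQ_\ell)$ should be a
Tate twist of the representation attached to a level one algebraic cusp form of motivic
weight at most $i$. Chenevier and Lannes \cite[Thm.~F]{CL} have classified these forms
up to weight $22$. There are eleven of them,
\begin{equation}\label{list}\tag{$*$}
1,\ \Delta_{11},\ \Delta_{15},\ \Delta_{17},\ \Delta_{19},\ \Delta_{21},\
\Delta_{19,7},\ \Delta_{21,5},\ \Delta_{21,9},\ \Delta_{21,13},\ \Sym^2\Delta_{11}.
\end{equation}
Here $\Delta_w$ comes from the elliptic cusp form of weight $w+1$, and the four forms
$\Delta_{w,v}$ come from vector-valued Siegel cusp forms of degree two. The
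representations attached to elliptic and Siegel forms are constructed in the cohomology
of moduli \emph{stacks} over $\BZ$. The usual ways of passing from a stack to a scheme,
namely level structures and generic hy\-per\-plane sections, both introduce primes of
bad reduction. One is therefore led to ask whether smooth projective schemes over $\BZ$
are subject to further restrictions, invisible to the automorphic theory.

In this paper we show that there are no further restrictions on the constituents in the
range covered by \eqref{list}, and that in fact all the Siegel representations of degree
two and level one occur, whatever their weight. The geometric result behind this is that
$\CM_{2,n}$ has a compactification which is a smooth projective scheme over $\BZ$, for
every $n\geq7$.

Let us explain the difficulty. Bergh's destackification theorem \cite{Be} turns a smooth
stack with diagonalizable stabilizers into a smooth space, over any base. It does not
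apply to $\overline\CM_{2,n}$, which has wild stabilizers in characteristics $2$, $3$
and $5$ however large $n$ is, because all the markings may move to a rational tail.
Smyth \cite{Sm} discovered how to replace a subcurve of genus one with few special
points by a Gorenstein singularity, and Battistella \cite{Ba} and Battistella--Carocci
\cite{BC} extended this idea to genus two; non-reduced curves like the ones below appear
in \cite{BC}. These papers exclude the small primes, where the singular curves can
acquire infinitesimal automorphisms. In genus one, Lekili and Polishchuk \cite{LP}
constructed one of Smyth's spaces over $\BZ$; it is singular when $n$ is large.

We follow Smyth's idea, but implement it by invariant theory. We apply Knudsen's
inductive construction \cite{Kn} to the family of \emph{all} curves $y^2+hy=f$ of
arithmetic genus two, including the non-reduced ones, and polarize the result by a
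perturbation of a class of the type $s\lambda+\psi-\delta$ used in \cite{Sm}.
Projectivity of the quotient is then automatic. The point is that four one-parameter
subgroups suffice to show, in every characteristic, that the semistable points have
diagonalizable stabilizers, and that the only singularities are products of the cones of
Lekili and Polishchuk. These can be resolved over $\BZ$.

We do not know whether the cohomology of every smooth proper Deligne--Mumford stack over
$\BZ$ can be realized by schemes. In particular, we prove nothing about Siegel forms of
degree three, which are needed from motivic weight $23$ on.

\section{Statements of the main results}

\subsection{The Galois representations}
We fix an embedding $\iota\colon\bar\BQ\to\bar\BQ_\ell$ whenever $\ell$-adic
coefficients occur. We give $\bar\BQ_\ell(-1)$ the Hodge--Tate weight $1$. A semisimple
representation is said to \emph{occur} in a representation $H$ if it is a direct summand
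of the semisimplification of $H$.

Let $S_{j,k}(\Sp_4(\BZ))$ be the space of Siegel cusp forms of level one and weight
$\Sym^j\otimes\det^k$, with $j\geq0$ and $k\geq3$. For a Hecke eigenform $F$ in this
space, let
\[
\rho_{F,\iota}\colon\Gal(\bar\BQ/\BQ)\to\GL_4(\bar\BQ_\ell)
\]
be the semisimple representation whose $L$-function is the spinor $L$-function of $F$,
cf.\ \cite{We}.

\subsection{The main results}
An automorphism of a smooth curve of genus two which fixes seven points is trivial.
Hence the moduli stack $\CM_{2,n}$ over $\BZ$ has no stabilizers for $n\geq7$.

\begin{theorem}\label{thmA}
Let $n\geq7$. There is a scheme $X_n$, smooth and projective over $\BZ$ with
geometrically irreducible fibers, which contains $\CM_{2,n}$ as an open subscheme.
\end{theorem}

\begin{theorem}\label{thmB}
Let $F\in S_{j,k}(\Sp_4(\BZ))$, $k\geq3$, be an eigenform which is not a
Saito--Kurokawa lift, and put $w=j+2k-3$. Let $n\geq\max(7,2w-6)$. Then $\rho_{F,\iota}$
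occurs in $H^w(X_{n,\bar\BQ},\bar\BQ_\ell)$, for all $\ell$ and $\iota$.
\end{theorem}

No Tate twist is needed here, so the degree $w$ is the smallest possible.

For $\pi$ in the list \eqref{list}, let $w(\pi)$ be its motivic weight, and let
$\rho_\pi$ be its Galois representation, normalized so that its smallest Hodge--Tate
weight is $0$.

\begin{corollary}\label{corC}
There is a smooth projective scheme $X$ over $\BZ$ with the following property. For
every $\pi$ in \eqref{list} and every $m\geq0$ with $i:=w(\pi)+2m\leq22$, the
representation $\rho_\pi(-m)$ occurs in $H^i(X_{\bar\BQ},\bar\BQ_\ell)$.
\end{corollary}

The corollary is unconditional. If one grants the automorphy of the constituents of
\'etale cohomology, then \cite[Thm.~F]{CL} shows that it is optimal: nothing else can
occur in degree at most $22$.

\subsection{The plan of the proof}
There are four steps.
\begin{itemize}
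\item \emph{Step 1.} To a family of Gorenstein curves over $Y_0$ we attach a tower of
projective morphisms $Y_n\to\dots\to Y_0$ which parametrizes $n$ marked points, and we
determine its singularities at the points which will matter.
\item \emph{Step 2.} For the family $y^2+hy=f$ we polarize $Y_n$ so that only these
points are semistable, and so that their stabilizers are finite and diagonalizable.
\item \emph{Step 3.} We resolve the quotient stack and apply Bergh's theorem.
\item \emph{Step 4.} We use the Hodge--Tate weight $0$ of $\rho_{F,\iota}$ to show that
it survives all these birational modifications.
\end{itemize}

\subsection{The lay-out of the paper}
The tower is constructed in \S\ref{s:prelim}. Its local structure and the resolution
procedure are the subject of \S\ref{s:ell}. Step 2 occupies \S\ref{s:git}. Steps 3 and 4
are carried out in \S\ref{s:proofs}.

\section{Preliminaries}\label{s:prelim}

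Throughout, $\kappa$ is an algebraically closed field. By a \emph{curve} over a
noetherian scheme we mean a flat projective morphism whose fibers are Gorenstein of pure
dimension one. The fibers need not be reduced.

\subsection{Inserting a point}
The following construction is due to Knudsen \cite[\S2]{Kn} for nodal curves. Its affine
part is the unprojection of Kustin and Miller \cite{KM}.

\begin{lemma}\label{insert}
Let $\CD\to S$ be a curve and let $\Delta$ be a section, with ideal $I$. Let
$\pi\colon\CD'=\Proj\Sym(I^\vee)\to\CD$.

\noindent{\rm(i)} $\CD'$ is a curve over $S$, its formation commutes with base change,
and there is a canonical isomorphism $\omega_{\CD'/S}\simeq\pi^*\omega_{\CD/S}$.

\noindent{\rm(ii)} The zero scheme of the section $1\in I^\vee$ of $\CO_{\CD'}(1)$ is a
section $\sigma$ of $\CD'\to S$. It lifts $\Delta$ and lies in the smooth locus.

\noindent{\rm(iii)} We have $I^\vee/\CO_\CD\simeq\Delta^*\omega^{-1}_{\CD/S}$. On an
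affine open where $\varphi\in I^\vee$ lifts a generator of this quotient,
\[
\CD'\setminus\sigma=\Spec\CO_\CD[t]/(at-\varphi(a)\mid a\in I).
\]

\noindent{\rm(iv)} The map $\pi$ is an isomorphism except over the points of $\Delta$
which are singular in their fiber. Over such a point its fiber is a projective line.
\end{lemma}

\begin{proof}
By duality, $\Ext^i(\CO_\Delta,\CO_\CD)$ vanishes for $i\neq1$ and equals
$\Delta^*\omega^{-1}_{\CD/S}$ for $i=1$, compatibly with base change. Hence $I^\vee$ is
an extension of this sheaf by $\CO_\CD$, is flat over $S$ and commutes with base change;
also $\Ext^i(I,\CO_\CD)=0$ for $i>0$. Locally $I^\vee$ is generated by $1$ and
$\varphi$, with the relations $a\varphi=\varphi(a)\cdot1$. So $\CD'$ is locally the
subscheme of $\BP^1_\CD$, with coordinates $(w_0:w_1)$, defined by the image of
\[
\psi=w_1\cdot1-w_0\cdot\varphi\colon\ I\boxtimes\CO(-1)\to\CO_{\BP^1_\CD}.
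\]
This gives (iii). The locus $w_0=0$ in $\CD'$ maps isomorphically to $\Delta$.

On each fiber over $S$ the map $\psi$ is injective, since it is so away from $\Delta$
and its source has no sections supported over $\Delta$. Therefore $\CD'$ is flat over
$S$, and $\psi$ is a resolution of $\CO_{\CD'}$. It follows that
$\Ext^i(\CO_{\CD'},\CO_{\BP^1_\CD})$ vanishes for $i\neq1$, and that for $i=1$ it is the
cokernel of $\psi\colon\CO\to I^\vee\boxtimes\CO(1)$. The same holds on the fibers. This
cokernel is locally generated by one element. Hence the fibers of $\CD'$ are Gorenstein
of pure dimension one, and the tautological surjection identifies the cokernel with
$\CO_{\CD'}(2)$. Thus $\omega_{\CD'/S}\otimes\pi^*\omega_{\CD/S}^{-1}$ is trivial
locally on $\CD$. The resolution also gives $R\pi_*\CO_{\CD'}=\CO_\CD$, so by duality
the direct image of this line bundle is canonically $\CO_\CD$. This proves (i). A
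section of a curve which is locally defined by one equation lies in the smooth locus,
whence (ii).

Away from $\Delta$, and on the smooth locus, $I^\vee$ is invertible and $\pi$ is an
isomorphism. At a point of $\Delta$ which is singular in its fiber, no $\varphi(a)$ is a
unit, for otherwise $b\varphi(a)=a\varphi(b)$ would show that $I=(a)$. So all the
equations of $\CD'$ vanish over this point. This proves (iv).
\end{proof}

We recall that if $\CD$ is given by an equation $uA+vB=0$ in a smooth surface over $S$,
and $\Delta$ by $u=v=0$, then one may take
\begin{equation}\label{cramer}
\varphi(u)=B,\qquad\varphi(v)=-A.
\end{equation}

\subsection{The tower}\label{ss:tower}
Let $\CC_0\to Y_0$ be a curve. We define inductively curves $\CC_j\to Y_j$ with disjoint
sections $\sigma_1,\dots,\sigma_j$ in the smooth locus. Put $Y_j=\CC_{j-1}$ and
$\CD=\CC_{j-1}\times_{Y_{j-1}}Y_j$, and let $I$ be the ideal of the diagonal $\Delta$.
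Following \cite[\S2]{Kn}, we let $\CC_j$ be $\Proj\Sym$ of the cokernel of the diagonal
map
\[
\CO_\CD\to I^\vee\oplus\CO_\CD(\sigma_1+\dots+\sigma_{j-1}).
\]
Away from $\sigma_1,\dots,\sigma_{j-1}$ this is the curve of Lemma \ref{insert}, and
$\sigma_j=\sigma$. Over the smooth locus of $\CD\to Y_j$ it is the blow-up of the
subschemes $\Delta\cap\sigma_i$, and the sections are the strict transforms. Let
$\rho_j\colon\CC_j\to\CC_{j-1}$ be the projection, and put
$\Lambda_j=\omega_{\CC_j/Y_j}(\sigma_1+\dots+\sigma_j)$. In both descriptions one finds
\begin{equation}\label{rec}
\Lambda_j\simeq(\rho_j^*\Lambda_{j-1})(\sigma_j).
\end{equation}
The construction commutes with base change and is equivariant for any group acting on
$\CC_0\to Y_0$.

A point $\xi\in Y_n(\kappa)$ consists of a point of $Y_0(\kappa)$, with fiber $C_0$, and
of points $p_j\in C_{j-1}$ for $1\leq j\leq n$, where $C_j$ is obtained from $C_{j-1}$
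by inserting $p_j$. Let $q_j$ be the image of $p_j$ in $C_0$. We say that the index $j$
\emph{lies over} $q_j$.

\begin{definition}
The index $j$ is \emph{old} at $\xi$ if, for some $i<j$, the image of $p_j$ in $C_i$ is
$\sigma_i$. Otherwise it is \emph{new}. It is \emph{singular} if it is new and $p_j$ is
a singular point of $C_{j-1}$.
\end{definition}

The first index lying over a point $q\in C_0$ is always new. If $q$ is a smooth point,
it is the only new index over $q$. Let $A_j$ be the pull-back to $Y_n$ of the line
bundle $\Lambda_{j-1}$ on $Y_j=\CC_{j-1}$. By \eqref{rec} there is a canonical section
\begin{equation}\label{sj}
s_j\in H^0(Y_n,\,A_j\otimes q_j^*\omega_{\CC_0/Y_0}^{-1}),
\end{equation}
which vanishes exactly where $j$ is old.

\begin{lemma}\label{old}
{\rm(i)} The conditions ``$j$ is old'' and ``$j$ is singular'' are closed on $Y_n$.

\noindent{\rm(ii)} Suppose that $\BG_m$ acts on $\CC_0\to Y_0$ and fixes $\xi$. If $j$
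is old at $\xi$, then $\BG_m$ acts trivially on the fiber $A_j(\xi)$.
\end{lemma}

\begin{proof}
Let $T_j\subset\CC_j$ be the zero set of $s_{j+1}$. It is closed, $T_0=\emptyset$, and
$T_j=\rho_j^{-1}(T_{j-1})\cup\sigma_j$; it contains all the markings. Let $N_j$ be the
set of non-smooth points of $\CC_j\to Y_j$ outside $T_j$. The map $\CC_j\to\CD$ is an
isomorphism over the smooth unmarked points, and $\sigma_j$ lies in the smooth locus.
Hence $N_j$ is the intersection of the non-smooth locus with $\rho_j^{-1}(N_{j-1})$, and
is closed by induction. This proves (i).

Inserting a point at a node or at a marking produces a smooth rational curve with three
special points. By induction, $C_j$ is therefore at worst nodal along $T_j$, and every
point of $T_j\cap C_j$ is a marking, or lies on a smooth rational component
$P\subset T_j$ with at least three special points. The group $\BG_m$ fixes the special
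points of such a $P$. It thus acts trivially on $P$, and on $\Lambda_j|_P$, which is the
sheaf of differentials with logarithmic poles at these points. At a marking, the residue
trivializes $\Lambda_j$. Applying this to $p_j\in T_{j-1}$ gives (ii).
\end{proof}

\begin{lemma}\label{ample}
Suppose that $Y_0$ is affine and $\omega_{\CC_0/Y_0}$ is ample. Then
$\bigotimes_jA_j^{\theta_j}$ is ample on $Y_n$, for all positive rational numbers
$\theta_j$.
\end{lemma}

\begin{proof}
We claim that $\Lambda_j$ is ample relative to $Y_j$ and nef on the fibers of
$\CC_j\to Y_0$. The first assertion follows by induction from \eqref{rec}, because
$\sigma_j$ meets any component of $C_j$ contracted in $C_{j-1}$. For the second, let
$\Gamma$ be an integral curve in a fiber. If $\Gamma\not\subset\sigma_j$, then
\eqref{rec} and induction give $\Lambda_j\cdot\Gamma\geq0$. If $\Gamma\subset\sigma_j$,
then $\Lambda_j|_\Gamma$ is trivial.

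By the first assertion, $\bigotimes_jA_j^{\epsilon_j}$ is ample for
$1\gg\epsilon_1\gg\dots\gg\epsilon_n>0$. By the second, it remains ample when the
exponents are increased.
\end{proof}

\section{Elliptic singularities}\label{s:ell}

Let $T$ and $T'$ be schemes of finite type over $\BZ$, with $\bar\BF_p$-valued points
$t$ and $t'$. We write $(T,t)\sim(T',t')$ if the completed strict local rings become
isomorphic after adjoining finitely many power series variables to each. By Artin
approximation \cite[Cor.~2.6]{Ar}, this means that there is a pointed scheme with smooth
maps to both. The number
\[
e(T,t)=\dim\big(\Omega_{T/\BZ}\otimes k(t)\big)-\dim_t(T\otimes\BF_p)
\]
is an invariant of this equivalence relation, and is additive in products.

\subsection{The cones $Z_r$}\label{ss:cones}
In this subsection, $\CC_0\to Y_0=\BA^5_\BZ$ is the family of Weierstrass cubics
\[
y^2+hy=x^3+a_2x^2+a_4x+a_6,\qquad h=a_1x+a_3.
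\]
Let $\CC_j^\circ\subset\CC_j$ be the affine curve obtained as follows: $\CC^\circ_0$ is
the affine cubic, $Y^\circ_j=\CC^\circ_{j-1}$, and $\CC^\circ_j$ is derived from
$\CC^\circ_{j-1}$ by Lemma \ref{insert} (iii), which adjoins a coordinate $t_j$. Thus
$Y^\circ_r\subset Y_r$ is the open set where all indices are new and no $q_j$ is at
infinity. We give $x,y,a_i$ the degrees $2,3,i$. The dualizing sheaves are all
trivialized by $dx/(2y+h)$, which has degree $-1$. So every $t_j$ may be taken
homogeneous of degree $1$.

The group $H$ of substitutions $(x,y)\mapsto(x+c_1,\,y+c_2x+c_3)$ acts on the tower. We
use $c_1$ and $c_3$ to move $p_1$ to $(0,0)$. By \eqref{cramer}, $\CC_1^\circ$ is then
given by
\begin{equation}\label{C1}
y=xt_1-h,\qquad t_1(xt_1-h)=x^2+a_2x+a_4.
\end{equation}
Since $c_2$ acts on $t_1$ by translation, it can be used to achieve $t_1(p_2)=0$. For
$r\geq2$ we let $Z_r\subset Y_r^\circ$ be the closed subscheme defined by these
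normalizations, so that $Y_r^\circ\simeq H\times Z_r$. It is the spectrum of a flat
graded $\BZ$-algebra with degree zero part $\BZ$. We denote its vertex by $0$. The
schemes $Z_r$ are the cones studied by Lekili and Polishchuk, and part (i) of the next
lemma is due to them \cite{LP}. We include the short proof.

\begin{lemma}\label{cones}
{\rm(i)} For $r\leq4$, $Z_r$ is an affine space. For $r\geq4$, its coordinate ring is
generated in degree $1$, and $e(Z_r,0)$ is independent of the characteristic and
strictly increasing in $r$.

\noindent{\rm(ii)} If $C_0$ is cuspidal and all $r$ indices are singular at a point
$\xi\in Z_r(\kappa)$, then $\xi=0$.
\end{lemma}

\begin{proof}
(i) Let $b=x(p_2)$. Over $Z_2$ the right hand side of the second equation in \eqref{C1}
factors as $(x-b)(x+c)$. By \eqref{cramer}, $\CC_2^\circ$ is given by
$(x-b)t_2=xt_1-h$ and $t_1t_2=x+c$. Eliminating $x$, we get the plane cubic
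\[
t_1t_2(t_2-t_1+a_1)+\alpha t_1+\beta t_2+\gamma=0,\qquad
\alpha=c,\ \ \beta=-b-c,\ \ \gamma=a_3-a_1c,
\]
over $Z_2=\Spec\BZ[a_1,\alpha,\beta,\gamma]$. A point $p_3=(v_1,v_2)$ on it determines
$\gamma$, so $Z_3=\Spec\BZ[a_1,\alpha,\beta,v_1,v_2]$. Over $Z_3$ the cubic becomes
\[
(t_1-v_1)(\alpha+Q_1)+(t_2-v_2)(\beta+Q_2)=0,
\]
with quadratic forms $Q_1,Q_2$ in the variables of degree $1$. Hence $\CC_3^\circ$ is
given by
\[
(t_1-v_1)t_3=\beta+Q_2,\qquad(t_2-v_2)t_3=-\alpha-Q_1.
\]
A point $p_4$ on this curve determines $\alpha$ and $\beta$. So $Z_4=\BA^6$, with all
coordinates of degree $1$. For $r\geq4$, the scheme $Z_{r+1}$ is the curve
$\CC_r^\circ$ over $Z_r$. It is obtained from $Z_r$ by adjoining $t_1,\dots,t_r$,
subject to relations of degree $2$. Therefore $e(Z_{r+1},0)=e(Z_r,0)+r-1$.

(ii) Since $p_1$ is the cusp, we have $a_3=a_4=0$, and $t^2-a_1t-a_2$ has a double root.
The curve \eqref{C1} is $x(t_1^2-a_1t_1-a_2-x)=0$. Its only singular point has $x=0$ and
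$t_1$ equal to the double root. As this point is $p_2$, we get $a_1=a_2=b=0$. So $\xi$
maps to the vertex of $Z_2$. For $j\geq2$, the fiber of $\CC_j^\circ$ over the vertex is
a cone. It is reduced, since each inserted line contains a smooth point. So it is smooth
away from its own vertex, and we conclude by induction.
\end{proof}

\begin{definition}
A scheme $T$ of finite type over $\BZ$ has \emph{elliptic singularities} if for every
$p$ and $t\in T(\bar\BF_p)$ we have $(T,t)\sim(Z_{r_1}\times\dots\times Z_{r_m},0)$, for
some $m\geq0$ and $r_i\geq5$.
\end{definition}

\subsection{The local structure of a tower}
Let now $\CC_0\to Y_0$ be any curve with $Y_0$ smooth over $\BZ$, and let
$\xi\in Y_n(\bar\BF_p)$. Let $m$ be the number of singular indices at $\xi$. Keeping
only these indices, we obtain a point $\xi'\in Y_m(\bar\BF_p)$.

\begin{lemma}\label{forget}
We have $(Y_n,\xi)\sim(Y_m,\xi')$.
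\end{lemma}

\begin{proof}
We compare deformations over Artin rings. Inserting a point changes the curve only above
that point, and depends only on its formal neighborhood. If $j$ is old, let $i$ be
minimal such that $p_j$ maps to $\sigma_i\in C_i$; then $i$ is new. No later new point
maps to $\sigma_i$. So a deformation of $\xi$ consists of a deformation of the sequence
of new points, together with a deformation of the old points above $\sigma_i$, for each
new $i$. The formal neighborhood of $\sigma_i$ is a pointed formal disc over the base.
Hence the second deformation problem is the same as for points colliding with a marking
on a fixed smooth curve, and is formally smooth by \cite[Thm.~2.7]{Kn}. Finally, a new
point which is not singular moves freely in the smooth locus, and its insertion does not
change the curve.
\end{proof}

A \emph{cusp} is a curve singularity with complete local ring $\kappa[[t^2,t^3]]$.
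Suppose that $C_0$ is reduced with planar singularities. We call the family
\emph{versal} at $C_0$ if the tangent space of $Y_0\otimes\bar\BF_p$ surjects onto
$\bigoplus_qT^1_{C_0,q}$, the sum of the spaces of first order deformations of the
singular points.

\begin{proposition}\label{local}
Suppose that $C_0$ is reduced with planar singularities, and that the family is versal
at $C_0$. Suppose that at most one singular index lies over each singular point which is
neither a node nor a cusp. Then $(Y_n,\xi)\sim(\prod_qZ_{r(q)},0)$, where $r(q)$ is the
number of singular indices over $q$, and $q$ runs through the cusps with $r(q)\geq5$.
\end{proposition}

\begin{proof}
By Lemma \ref{forget} we may assume that all indices are singular. For a singular point
$q$, let $D_q$ be the base of its formal miniversal deformation over $W(\bar\BF_p)$.
Apply the construction of the tower to this deformation, using the points which lie over
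$q$, and let $D'_q\to D_q$ be the resulting formal germ. By versality, the completion of
$Y_0$ is formally smooth over $\prod D_q$. The completion of $Y_n$ at $\xi$ is its base
change to $\prod D_q'$. It therefore suffices to determine each $D'_q$ up to formally
smooth factors, and for this we may use any family which is versal for $q$.

If $r(q)\leq1$, then $D'_q$ is the base or the total space of the miniversal deformation
of a hypersurface singularity, and is formally smooth. If $q$ is a node, we use a smooth
atlas of $\overline\CM_2$. Its tower consists of atlases of the smooth stacks
$\overline\CM_{2,r}$, cf.\ \cite[\S2]{Kn}, so $D'_q$ is again formally smooth. If $q$ is
a cusp, we use the Weierstrass family. It is versal in every characteristic, since $T^1$
of $y^2=x^3$ is spanned by $1,x,x^2,y,xy$. The result now follows from Lemma
\ref{cones}.
\end{proof}

\subsection{Resolution}

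\begin{proposition}\label{resolve}
Let $T$ have elliptic singularities. There is a sequence of blow-ups $\widetilde T\to T$,
with centers lying over the non-smooth locus of $T\to\Spec\BZ$, such that $\widetilde T$
is smooth over $\BZ$. It is equivariant for any action of a smooth group scheme on $T$.
\end{proposition}

\begin{proof}
The Weierstrass family is versal at all of its fibers. By Proposition \ref{local} and
Lemma \ref{cones} (ii), a closed point of $Z_r\setminus0$ is therefore smooth, or
equivalent to $(Z_{r'},0)$ with $r'<r$. Let $K=\prod Z_{r_i}$, with all $r_i\geq5$. It
follows that $K\setminus0$ has elliptic singularities, and that $e$ takes values
strictly smaller than $e(K,0)$ on it. As $K$ is a cone generated in degree $1$, its
blow-up along the vertex section is a line bundle over $\Proj\CO(K)$, and $K\setminus0$
is a $\BG_m$-torsor over the same scheme. So this blow-up also has elliptic
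singularities, with $e<e(K,0)$.

The function $e$ is upper semicontinuous on $T$, and vanishes exactly on the smooth
locus. If its maximum is positive, we blow up the closed set where the maximum is
attained, with its reduced structure. This center is stable under smooth group actions.
Its formation commutes with smooth morphisms, so near each of its points it corresponds
to the vertex section of some $K$. Hence the blow-up has elliptic singularities and a
smaller maximum of $e$. We conclude by induction.
\end{proof}

\section{The genus two tower}\label{s:git}

\subsection{The family and the polarization}
Let $\BS$ be the total space of $\CO(3)$ on $\BP^1_\BZ$, with homogeneous coordinates
$(x,z,y)$ of weights $(1,1,3)$. Let $Y_0=\BA^{11}_\BZ$ be the space of pairs of binary
forms $h=\sum h_ix^iz^{3-i}$ and $f=\sum f_ix^iz^{6-i}$. Let
$\CC_0\subset\BS\times Y_0$ be the curve
\[
\Phi:=y^2+hy-f=0.
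\]
Let $G=U\rtimes\GL_2$ be the group of substitutions
\[
(x,z,y)\mapsto\big(M(x,z),\ \det(M)\,y+g(x,z)\big),
\]
where $M\in\GL_2$, and $g$ lies in the group $U\simeq\BG_a^4$ of binary cubic forms. It
acts on $\CC_0\to Y_0$. The form $(x\,dz-z\,dx)\wedge dy/\Phi$ is invariant, so its
residue gives a $G$-equivariant isomorphism $\omega_{\CC_0/Y_0}\simeq\CO(1)$.

We fix $n\geq7$ and write $Y=Y_n$. Let $Y^{\rm sm}\subset Y$ be the open set where $C_0$
is smooth and all indices are new. The description of a smooth curve of genus two as a
double cover of its canonical image gives $[Y^{\rm sm}/G]=\CM_{2,n}$.

We choose rational numbers
\begin{equation}\label{weights}
0.95<\theta_j<1.05\quad(1\leq j\leq n),\qquad1.7<\tau<1.8,
\end{equation}
which will be required to avoid finitely many hyperplanes in Proposition \ref{stab}. Put
\[
\CL=\bigotimes_jA_j^{\theta_j}\otimes{\det}^{\tau}.
\]
Here $\det$ is the trivial line bundle, with $G$ acting on its fibers by $\det(M)$. By
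Lemma \ref{ample}, $\CL$ is an ample $G$-linearized $\BQ$-line bundle. We let
$Y^\sst\subset Y$ be the union of the non-vanishing loci of the $G$-invariant sections
of its positive powers.

\begin{lemma}\label{nonempty}
We have $Y^{\rm sm}\subset Y^\sst$.
\end{lemma}

\begin{proof}
The bracket $[ij]=x_iz_j-x_jz_i$ is an invariant section of
$q_i^*\CO(1)\otimes q_j^*\CO(1)\otimes\det$. The discriminant
$\delta=2^{-12}\operatorname{disc}(4f+h^2)$ has integer coefficients and vanishes
exactly on the singular curves, cf.\ \cite{Li}. It is an invariant section of
$\det^{-10}$.

At a point of $Y^{\rm sm}$, at most two of the $q_j$ lie over any given point of
$\BP^1$. Their total weight is less than $2.1<\frac12\sum\theta_j$. Let $N$ be
sufficiently divisible. Write down a list containing $N\theta_j$ copies of each $j$,
grouped according to the image of $q_j$ in $\BP^1$, and pair the first half of the list
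with the second half, in order. The product $B$ of the corresponding brackets does not
vanish at our point. Neither does
\[
B\cdot\delta^{\,N(\sum\theta_j-2\tau)/20}\cdot\prod_js_j^{N\theta_j},
\]
and this is an invariant section of $\CL^N$.
\end{proof}

\subsection{Semistable points}\label{ss:HM}
We first put the singular points of $C_0$ in normal form, in any characteristic. Let $q$
be such a point. Using $G(\kappa)$ we may assume that $q=(0,1,0)$. Then
\begin{equation}\label{nf1}
x\mid h,\qquad x^2\mid f.
\end{equation}
If $q$ is not a node, the quadratic part of $\Phi$ at $q$ is a square, and after a
substitution in $U(\kappa)$ we have $x^2\mid h$ and $x^3\mid f$. If $f_3\neq0$, then $q$
is a cusp. So if $q$ is neither a node nor a cusp, we may assume that
\begin{equation}\label{nf2}
x^2\mid h,\qquad x^4\mid f.
\end{equation}
If $C_0$ is not reduced, then $\Phi$ is a square, and we may assume that $h=f=0$.

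\begin{proposition}\label{ss}
Let $\xi\in Y^\sst(\kappa)$.

\noindent{\rm(a)} There are at least four new indices.

\noindent{\rm(b)} If $q\in C_0$ is singular, there are at least two new indices $j$ such
that $q_j$ and $q$ have different images in $\BP^1$.

\noindent{\rm(c)} If $q\in C_0$ is singular and is neither a node nor a cusp, at most
one singular index lies over $q$.

\noindent{\rm(d)} If $C_0$ is not reduced, there are at most three singular indices.
\end{proposition}

\begin{proof}
For $a,b\in\BZ$, consider the cocharacter
\[
\nu_{a,b}(\lambda)\colon(x,z,y)\mapsto(\lambda^{-b}x,\ \lambda^{-a}z,\ \lambda^{-a-b}y)
\]
of $G$. It multiplies $h_i$ by $\lambda^{(2-i)a+(i-1)b}$ and $f_i$ by
$\lambda^{(4-i)a+(i-2)b}$. It acts on the fiber of $\CO(1)$ with weight $a$ at $x=0$ and
with weight $b$ at $z=0$, and on $\det$ with weight $-a-b$. If $a<b$, every point of
$\BP^1$ other than $x=0$ tends to $z=0$ as $\lambda\to0$.

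Suppose that $\nu_{a,b}(\lambda)(h,f)$ has a limit as $\lambda\to0$. As $Y\to Y_0$ is
proper, $\xi_0=\lim\nu_{a,b}(\lambda)\xi$ exists too. Let $J$ be the set of indices
which are new at $\xi_0$ and lie over $x=0$, and let $J'$ be the set of the other
indices which are new at $\xi_0$. By \eqref{sj} and Lemma \ref{old} (ii), the weight of
$\nu_{a,b}$ on $\CL(\xi_0)$ is
\begin{equation}\label{mu}
\mu=a\sum_{j\in J}\theta_j+b\sum_{j\in J'}\theta_j-(a+b)\tau.
\end{equation}
An invariant section of $\CL^N$ which does not vanish at $\xi$ pulls back, along
$\lambda\mapsto\nu_{a,b}(\lambda)\xi$, to a regular section with a zero of order $N\mu$
at $\lambda=0$. Hence $\mu\geq0$. Moreover, by Lemma \ref{old} (i), an index which is
new at $\xi_0$ is new at $\xi$, and an index which is singular at $\xi$ is new at
$\xi_0$.

We apply this to four cocharacters, using the normal forms above.
\[
\begin{array}{c|c|c|c}
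&(a,b)&\text{the limit exists}&\text{the inequality }\mu\geq0\\ \hline
\text{(a)}&(1,1)&\text{always}&\sum_{J\cup J'}\theta_j\geq2\tau\\
\text{(b)}&(0,1)&\text{under \eqref{nf1}}&\sum_{J'}\theta_j\geq\tau\\
\text{(c)}&(-1,0)&\text{under \eqref{nf2}}&\sum_{J}\theta_j\leq\tau\\
\text{(d)}&(-1,-1)&\text{if }h=f=0&\sum_{J\cup J'}\theta_j\leq2\tau
\end{array}
\]
By \eqref{weights}, these give $|J\cup J'|\geq4$, $|J'|\geq2$, $|J|\leq1$ and
$|J\cup J'|\leq3$, respectively. The four assertions follow.
\end{proof}

\subsection{Singularities}

\begin{proposition}\label{sing}
The scheme $Y^\sst$ has elliptic singularities.
\end{proposition}

\begin{proof}
Let $\xi\in Y^\sst(\bar\BF_p)$. Suppose first that $C_0$ is reduced. By Propositions
\ref{local} and \ref{ss} (c), it is enough to show that the family is versal at $C_0$.
The direct image of $\CO_{C_0}$ on $\BP^1$ is $\CO\oplus\CO(-3)$. So the tangent space
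of $Y_0\otimes\bar\BF_p$ is $H^0(C_0,\CO(6))$, and $H^1(C_0,\CO(m))=0$ for $m\geq2$. The
sum of the spaces $T^1$ is the quotient of $\CO_{C_0}(6)$ by the Jacobian ideal. It
therefore suffices to find in this ideal a form of degree at most $4$ which is not a
zero divisor on $C_0$.

The cubic form $2y+h$ will do, unless it vanishes on a component. In that case this
component is inseparable over $\BP^1$, so $p=2$ and $h=0$. Then
$\partial f/\partial x=zE$ and $\partial f/\partial z=xE$, where
$E=f_1z^4+f_3x^2z^2+f_5x^4$. The form $E$ lies in the Jacobian ideal sheaf, and is
non-zero because $f$ is not a square.

Suppose now that $C_0$ is not reduced. By Proposition \ref{ss} (c) and (d), there are
$m\leq3$ singular indices, and they lie over distinct points of $\BP^1$. Near the point
$\xi'$ of Lemma \ref{forget}, the scheme $Y_m$ is thus the subscheme of
$Y_0\times\BS^m$ given by the $m$ equations $\Phi(q_j)=0$. These are independent affine
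linear conditions on $f$. So $Y$ is smooth over $\BZ$ at $\xi$.
\end{proof}

\subsection{Stabilizers}
This is the step where the small primes are dealt with. Stabilizers are understood as
group schemes.

\begin{proposition}\label{stab}
The stabilizer $\Gamma\subset G_\kappa$ of any $\xi\in Y^\sst(\kappa)$ is
diagonalizable. If $(\theta_1,\dots,\theta_n,\tau)$ lies outside a certain finite union
of hyperplanes, all these stabilizers are finite.
\end{proposition}

\begin{proof}
For $c\in\BP^1(\kappa)$, let $d_c$ be the number of new indices lying over $c$. We claim
that
\begin{equation}\label{four}
\sum_c\min(2,d_c)\geq4.
\end{equation}
If all $d_c\leq2$, this is Proposition \ref{ss} (a). If $d_c\geq3$, then $C_0$ is
singular over $c$, since there are at most two points over $c$ and a smooth point
carries at most one new index. In this case \eqref{four} follows from Proposition
\ref{ss} (b).

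We show that $\Gamma\cap U$ is trivial. Let $R$ be a $\kappa$-algebra, and let
$g\in U(R)$ fix $\xi$. Since $g$ preserves $\Phi$, we have $2g=0$ and $g(g+h)=0$. We may
therefore assume that $\kappa$ has characteristic $2$. By \eqref{four}, it suffices to
show that the cubic form $g$ vanishes to order at least $\min(2,d_c)$ at each $c$. Take
$d_c\geq1$, let $i$ be the first index over $c$, and choose coordinates with $z=1$ in
which $q_i$ is the point $x=y=0$. As $g$ fixes $q_i$, we have $g(0)=0$. Suppose that
there is a second new index $j$ over $c$.

If $q_j\neq q_i$, then $h(0)\neq0$. So $g+h$ is a unit in $R[[x]]$, and $g=0$.

If $q_j=q_i$, this point is singular. By \eqref{cramer} we may take for $\varphi$ the
homomorphism with $\varphi(x)=y+h$. An element of $I^\vee$ is determined by its value on
the non-zero divisor $x$. Hence $g$ pulls $\varphi$ back to $\varphi+g/x$, and acts on
the inserted line in $C_i$ by $t\mapsto t+g'(0)$. Since $j$ is new, the image of $p_j$
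on this line is different from $\sigma_i$, which is the point $t=\infty$. This image is
fixed by $g$, so $g'(0)=0$.

Thus $\Gamma$ embeds in $\GL_2$. By \eqref{four} it fixes two distinct points of
$\BP^1$. So it lies in a split torus, and is diagonalizable.

If $\Gamma$ is not finite, it contains a copy of $\BG_m$. After conjugation we may
assume that $\xi$ is fixed by some $\nu_{a,b}\neq1$. The diagonal torus of $\GL_2$ acts
linearly on a product $\BA^{11}\times\BP^N$ containing $Y$. So its stabilizers are
defined by subsets of a finite set of characters, and we may take $(a,b)$ from a finite
set which is independent of $\xi$, $\kappa$ and the weights. Applying \eqref{mu} to
$\nu_{a,b}$ and to its inverse gives $\mu=0$. But $\mu$ is a non-zero linear form in
$(\theta_1,\dots,\theta_n,\tau)$. Indeed, either $a+b\neq0$, or $a=-b\neq0$ and
$\theta_1$ has coefficient $\pm a$, the index $1$ being new. Only finitely many such
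forms occur.
\end{proof}

From now on the weights are chosen as in Proposition \ref{stab}.

\subsection{The quotient}
The group $G$ is not reductive. We first divide by $U$, by means of a finite flat slice.

\begin{proposition}\label{quot}
The stack $[Y^\sst/G]$ has finite inertia, and its coarse moduli space is projective
over $\BZ$.
\end{proposition}

\begin{proof}
Let $\Sigma\subset Y_0$ be given by $f_0=f_2=f_4=f_6=0$. The action map
$U\times\Sigma\to Y_0$ is a map between affine spaces of the same dimension. It is
homogeneous if $g$ and $h$ have degree $1$ and $f$ has degree $2$. A geometric point
above the origin has $h=\pm2g$ and $f=-g^2$. The lowest power of $x$ in a non-zero
square is even, so $g=0$. Hence the action map is finite, and therefore also flat and
surjective. In other words, $\Sigma\to[Y_0/U]$ is a finite flat covering.

Let $R$ be the ring of sections of the powers of a sufficiently divisible power of
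$\CL$, and let $R_\Sigma=R\otimes_{\CO(Y_0)}\CO(\Sigma)$. These are finitely generated
$\BZ$-algebras. By base change, $[\Spec R/U]$ is the quotient of $\Spec R_\Sigma$ by a
finite flat groupoid, whose ring of invariants is $R^U$. By \cite[V, Thm.~4.1]{SGA},
$R_\Sigma$ is integral over $R^U$, and $\Spec R^U$ is the coarse moduli space. By the
Artin--Tate lemma, $R^U$ is finitely generated. Every $U$-orbit in $Y$ meets
$\Proj R_\Sigma$. So $Y\to Y':=\Proj R^U$ is everywhere defined, and $Y'$ is the coarse
moduli space of $[Y/U]$.

Now $\GL_2=G/U$ acts on $Y'$, and $Y^\sst$ is the inverse image of its semistable locus
$Y'^{\sst}$. By Seshadri \cite{Se}, $R^G$ is finitely generated. Its part of degree zero
is finite over $\BZ$, because $H^0(Y,\CO)$ is finite over $\CO(Y_0)$ and $\nu_{1,1}$
contracts $Y_0$ to the origin. So $P=\Proj R^G$ is projective over $\BZ$. Both morphisms
\[
[Y^\sst/G]\to[Y'^{\sst}/\GL_2]\to P
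\]
are adequately affine in the sense of Alper, and push the structure sheaf forward to the
structure sheaf. For the first this can be checked after base change to $Y'^{\sst}$,
where it is a coarse moduli map \cite[\S4.2, \S8.2]{Al}. For the second, see
\cite[\S9.1]{Al}. Hence $P$ is an adequate moduli space of $[Y^\sst/G]$. The diagonal of
this stack is affine, and is quasi-finite by Proposition \ref{stab}. A stack with
quasi-finite separated diagonal which has an adequate moduli space has finite inertia,
and this space is its coarse moduli space \cite[Thm.~8.3.2]{Al}.
\end{proof}

\section{Proofs of Theorems \ref{thmA} and \ref{thmB}}\label{s:proofs}

\subsection{Proof of Theorem \ref{thmA}}
We use the following result.

\begin{theorem}[{Bergh \cite[Thm.~1.2]{Be}}]\label{bergh}
Let $\CX$ be an algebraic stack which is smooth and of finite presentation over a
quasi-compact scheme $S$, with finite inertia and diagonalizable stabilizers. There is a
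sequence $\CX'\to\CX$ of blow-ups and root stacks, with centers smooth over $S$ and of
positive codimension, such that the coarse space of $\CX'$ is smooth over $S$. The
sequence is functorial for smooth stabilizer preserving maps.
\end{theorem}

Let $\widetilde Y\to Y^\sst$ be the $G$-equivariant resolution given by Propositions
\ref{sing} and \ref{resolve}, and let $\CX=[\widetilde Y/G]$. This stack is smooth over
$\BZ$, and is representable and projective over $[Y^\sst/G]$. By Propositions \ref{stab}
and \ref{quot}, it satisfies the hypotheses of Theorem \ref{bergh}. We let $X_n$ be the
coarse space of $\CX'$. It is smooth over $\BZ$.

A root stack does not change the coarse space. A blow-up induces a projective morphism
of coarse spaces, since a power of its relatively ample bundle descends. So $X_n$ is
projective over $P$, and hence over $\BZ$.

By Lemma \ref{nonempty}, $\CM_{2,n}$ is open in $[Y^\sst/G]$. It is smooth, so it is not
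affected by the resolution. The map $\CM_{2,n}\to\Spec\BZ$ is smooth and stabilizer
preserving, so by functoriality it is not affected by $\CX'\to\CX$ either. Thus
$\CM_{2,n}$ is open in $X_n$. Finally, $Y$ is flat over $Y_0$ with smooth and
geometrically connected generic fiber. So $Y_{\bar\BQ}$ is irreducible, and so is
$X_{n,\bar\BQ}$. As $X_n$ is smooth and proper, all of its fibers are geometrically
irreducible.\qed

\subsection{A birational lemma}
The next lemma is a form of Grothendieck's coniveau argument. We write $W_\bullet$ for
the weight filtration.

\begin{lemma}\label{coniveau}
Let $\CA$ be a smooth connected Deligne--Mumford stack over $\BQ$ which has a finite
\'etale cover by a quasi-projective scheme. Let $M\subset W_wH^w(\CA(\BC),\bar\BQ)$ be a
subspace such that $M_\iota=M\otimes_\iota\bar\BQ_\ell$ is Galois stable for all $\ell$
and $\iota$. Suppose that, for one $\iota$, the representation $M_\iota$ is irreducible
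and has $0$ among its Hodge--Tate weights. Let $X$ be a smooth projective variety over
$\BQ$, with a dense open $V$ which maps dominantly to $\CA$. Then $M_\iota$ is a
subquotient of $H^w(X_{\bar\BQ},\bar\BQ_\ell)$ for all $\ell$ and $\iota$.
\end{lemma}

\begin{proof}
For a smooth variety, $W_wH^w$ is the image of $H^w$ of any smooth compactification
\cite[II, 3.2.17]{De}. So it is enough to show that the kernel $N$ of
$M\to H^w(V(\BC),\bar\BQ)$ is zero.

Let $T^\circ\to\CA$ be a connected finite \'etale cover by a scheme, with smooth
projective compactification $T$. Then $M$ embeds in the image of
$H^w(T)\to H^w(T^\circ)$. The dominant map $V\times_\CA T^\circ\to T^\circ$ has a
section over a finite \'etale cover of some dense open $T'\subset T^\circ$. Hence $N$
maps to zero in $H^w(T')$. By \cite[III, 8.2.8]{De}, the kernel of $H^w(T)\to H^w(T')$
is the image of $H^{w-2}(D)(-1)$, for a smooth projective $D$ (we may assume that
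$T\setminus T'$ is a divisor). So all Hodge--Tate weights of $N_\iota$ are positive.
Taking the $\iota$ for which $M_\iota$ is irreducible, we find $N=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Let $\CA_2$ be the moduli stack of principally polarized abelian surfaces over $\BQ$.
Let $\BV$ be the first cohomology of the universal abelian surface, and put
$d=w-3=j+2k-6$. Let $\BV_F\subset\BV^{\otimes d}$ be a direct summand of highest weight
$(j+k-3,\,k-3)$. We need the following facts.
\begin{itemize}
\item The Hecke eigenspace $M$ of $F$ in the inner cohomology
$H^3_!(\CA_2(\BC),\BV_F)\otimes\bar\BQ$ has dimension four. Each $M_\iota$ is Galois
stable, with semisimplification $\rho_{F,\iota}$ and with Hodge--Tate weights $0$,
$k-2$, $j+k-1$, $w$. See \cite{We} and \cite{Pe}.
\item The representation $\rho_{F,\iota}$ is irreducible for a set of primes $\ell$ of
density one \cite{Ws}. The hypothesis there is that $F$ is neither CAP nor endoscopic.
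In level one, this excludes only the Saito--Kurokawa lifts, cf.\ \cite{Pe}.
\end{itemize}

Let $\CA$ be the $d$-th fiber power of the universal abelian surface. The
multiplication maps on the $d$ factors split the Leray spectral sequence, and cut out
$H^3(\CA_2,\BV^{\otimes d})$ as a direct summand of $H^w(\CA)$, compatibly in Betti and
\'etale cohomology. Inner cohomology is pure, so $M\subset W_wH^w(\CA)$. Since
$n\geq2d$, we have the map
\[
\CM_{2,n,\BQ}\to\CA,\qquad(C,p_1,\dots,p_n)\mapsto
\big(\operatorname{Jac}C,\ ([p_{2i-1}+p_{2i}-K_C])_{1\leq i\leq d}\big).
\]
It is dominant, because the Torelli map is dominant in genus two and
$\Sym^2C\to\operatorname{Pic}^2C$ is surjective. We conclude by Lemma \ref{coniveau},
applied to $X_{n,\BQ}$.\qed

\subsection{Proof of Corollary \ref{corC}}
The forms $\Delta_{19,7}$, $\Delta_{21,5}$, $\Delta_{21,9}$ and $\Delta_{21,13}$ come
from the eigenforms in $S_{j,k}(\Sp_4(\BZ))$ with $(j,k)=(6,8)$, $(4,10)$, $(8,8)$ and
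$(12,6)$, cf.\ \cite{CL}. By Theorem \ref{thmB}, their representations occur in the
cohomology of $X_{36}$, in degree $w(\pi)$.

For the elliptic forms we use the cones of \S\ref{ss:cones}. By Lemma \ref{cones} and
the proof of Proposition \ref{resolve}, the scheme $\Proj\CO(Z_{20})$ is projective over
$\BZ$ and has elliptic singularities. Let $X'$ be its resolution. A dense open of
$X'_\BQ$ maps dominantly to the $d$-th fiber power of the universal elliptic curve, for
every $d\leq20$. By \cite{Df}, the representation attached to $\Delta_w$ is the inner
cohomology of $\CM_{1,1}$ with coefficients in the $(w-2)$-nd symmetric power of the
standard local system. It has Hodge--Tate weights $0$ and $w$, and is irreducible
\cite{Ri}. As above, Lemma \ref{coniveau} shows that it occurs in $H^w(X')$ for
$w\leq21$.

By the K\"unneth formula, the representation attached to $\Sym^2\Delta_{11}$ occurs in
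$H^{22}(X'\times X')$, and $X=X_{36}\times X'\times X'\times\BP^{11}$ has the required
property.\qed

\end{document}
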